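\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem*{theorem*}{Theorem}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Example}[Theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbb G}
\newcommand{\M}{\mathcal M}
\newcommand{\Po}{\mathcal P}
\newcommand{\E}{\mathcal E}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\osc}{\operatorname*{osc}}
\newcommand{\avg}{\operatorname*{avg}}
\newcommand{\e}{\varepsilon}

\begin{document}

\title[Partial regularity for fully nonlinear subelliptic equations]{Partial regularity up to the boundary\\ for fully nonlinear subelliptic equations}
\author{Claude}
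\date{Autonomous unpublished manuscript}

\begin{abstract}
We study viscosity solutions of fully nonlinear equations structured on an arbitrary system of smooth H\"ormander vector fields. The equation has H\"older continuous coefficients and any ellipticity ratio, and it need not be convex or concave. When the nonlinearity is uniformly $C^1$ in the Hessian, we prove that solutions are $C^{2,\alpha}$ outside a closed set of positive codimension, and that this set stays away from the non-characteristic boundary. The proof rests on a measure estimate for contact sets, which yields a pointwise $W^{2,\varepsilon}$ estimate for measurable coefficients, and on a self-improvement of this estimate that avoids differentiating the equation.
\end{abstract}

\maketitle

\section{Introduction}

For a uniformly elliptic equation $F(D^2u)=0$ in Euclidean space, it is well understood how far a viscosity solution can be from a classical one. The estimates of Krylov--Safonov \cite{KS} and Caffarelli \cite{Caf} lead to $C^{1,\alpha}$ regularity, and the Evans--Krylov theorem gives $C^{2,\alpha}$ regularity when $F$ is convex or concave; see \cite{CC}. Without convexity there are singular solutions \cite{NV}. Armstrong, Silvestre and Smart \cite{ASS} proved that the singular set has positive codimension if $DF$ is uniformly continuous. They apply Lin's $W^{2,\e}$ estimate \cite{Lin} to the derivatives of $u$, and then use Savin's theorem on flat solutions \cite{Savin}.

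Solutions behave better at the boundary. Building on Krylov's estimate for the normal derivative \cite{Krylov}, Silvestre and Sirakov \cite{SS} showed that, for such $F$ and smooth data, there are no singular points near the boundary.

In this paper we prove both theorems for degenerate equations. Let $X_1,\dots,X_m$ be smooth vector fields on an open set $O\subset\R^n$ whose commutators of length at most $s$ span $\R^n$ at every point, and let $d$ be their Carnot--Carath\'eodory distance. Write $\nabla_Xu=(X_iu)$ and $X^2u=(X_iX_ju)$, and let $D_X^2u$ be the symmetric part of $X^2u$. We consider
\begin{equation}\label{eq}
F(D_X^2u,\nabla_Xu,z)=0\qquad\text{in }\Omega\Subset O.
\end{equation}
Let $M_m(\lambda,\Lambda)$ be the set of symmetric $m\times m$ matrices with eigenvalues in $[\lambda,\Lambda]\subset(0,\infty)$. Let $\M^-(H)$ and $\M^+(H)$ be the minimum and the maximum of $\tr(AH)$ over $A\in M_m(\lambda,\Lambda)$. Our hypotheses, for some $K\ge1$, $\alpha\in(0,1)$ and a modulus of continuity $\omega$, are
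\begin{gather}
\M^-(H-H')-K|p-p'|\le F(H,p,z)-F(H',p',z)\le \M^+(H-H')+K|p-p'|,\tag{F1}\label{F1}\\
|F(H,p,z)-F(H,p,z')|\le K(1+|H|+|p|)\,d(z,z')^\alpha,\tag{F2}\label{F2}\\
|D_HF(H,p,z)-D_HF(H',p,z)|\le\omega(|H-H'|).\tag{F3}\label{F3}
\end{gather}

There is a general higher regularity theory for fully nonlinear subelliptic equations once a solution is known to be classical \cite{Street2}. For linear equations in Carnot groups, Schauder estimates hold at non-characteristic boundary points \cite{Jerison,BCC,BGM}. Viscosity solutions of \eqref{eq}, however, require estimates for measurable coefficients. In the Heisenberg group, Harnack inequalities were proved under a Cordes--Landis restriction on $\Lambda/\lambda$ \cite{GT,Tralli} or for continuous coefficients \cite{AGT}. Abedin and Tralli \cite{AT} developed a boundary theory in that setting, and singled out the lack of an Aleksandrov--Bakelman--Pucci (ABP) principle as the main obstruction to a Caffarelli--Krylov--Safonov theory. Their paper is the starting point of this one. Very recently, Aleksandrov estimates for kinetic equations were obtained from entropy bounds for the adjoint equation. We refer to Hao and Zhang \cite{HZ} and to the exposition \cite{LMM}, which attributes the argument to the AI model Astra and also reports an analogous estimate on Carnot groups of step two.

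These Aleksandrov estimates bound a solution by an $L^p$ norm of the source. The second order theory uses a different aspect of the ABP principle, namely a lower bound for the measure of the set where a supersolution can be touched from below by paraboloids. The Euclidean proof of this bound applies the area formula to a gradient map. In our setting the Jacobian of that map involves second derivatives which the equation does not control. There is also a second obstacle to following \cite{ASS}. Equation \eqref{eq} cannot be differentiated, since general vector fields have no symmetries and the coefficients are only H\"older continuous.

\subsection{Main Results} We describe the results informally here and give the precise statements in the body of the paper. None of them restricts the ellipticity ratio or the step. Under the Pucci inequalities alone, and hence for equations with bounded measurable coefficients, we prove
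\begin{enumerate}
\item[(i)] a growth lemma for the contact sets of supersolutions, Theorem \ref{growth};
\item[(ii)] a pointwise $W^{2,\e}$ estimate, and second order differentiability almost everywhere, Theorem \ref{W2e}.
\end{enumerate}
For solutions of \eqref{eq} we prove
\begin{enumerate}
\item[(iii)] under \eqref{F1}--\eqref{F2}, which allow Isaacs equations, an expansion of order $2+\kappa$ at almost every point, with a constant in $L^q$ for some $\kappa,q>0$, Theorem \ref{W2k};
\item[(iv)] under \eqref{F1}--\eqref{F3}, interior partial regularity, Theorem \ref{partial};
\item[(v)] under \eqref{F1}--\eqref{F3}, full regularity near the non-characteristic boundary, Theorem \ref{bdry}.
\end{enumerate}
The last two results combine as follows.

\begin{theorem*}
Assume \eqref{F1}--\eqref{F3}, and let $u\in C(\Omega)$ be a bounded viscosity solution of \eqref{eq}. Then $u$ is locally $C^{2,\alpha}_X$ outside a relatively closed set $\Sigma\subset\Omega$, and for every $\Omega'\Subset\Omega$
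\[
|\{z\in\Omega':d(z,\Sigma)<r\}|\le Cr^\gamma\qquad\text{for all }r>0.
\]
The exponent $\gamma>0$ depends only on $X,\Omega,\lambda,\Lambda,K,\alpha$. Suppose also that $\partial\Omega$ is smooth and non-characteristic near $z_*$, and that $u$ takes smooth boundary values there. Then $z_*\notin\overline\Sigma$, and $u$ is $C^{2,\beta}_X$ up to the boundary near $z_*$ for some $\beta>0$.
\end{theorem*}

In particular $\Sigma$ has Euclidean Hausdorff dimension less than $n$. In a Carnot group of homogeneous dimension $Q$, its metric Hausdorff dimension is at most $Q-\gamma$. Neither $\Sigma$ nor the exclusion of characteristic points can be removed; see Example \ref{example}. To our knowledge, (i)--(v) are new already in the Heisenberg group. The dimension bound also appears to be new for uniformly elliptic equations with H\"older coefficients, since the extensions of \cite{ASS} that we know, such as \cite{dPT,GH}, obtain it from one derivative of the data.

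Two ideas drive the proofs. The first replaces the area formula by a barrier. Given a compact set $E$ of small measure, we find a small function with \emph{bounded} second horizontal derivatives which is a strict subsolution on $E$ and almost a subsolution elsewhere. It plays the role of the Landis potential in \cite{AT}, and it shows that a contact set cannot be small. We obtain it from the Hahn--Banach theorem and a non-concentration estimate for adjoint measures. The use of the adjoint equation goes back to \cite{FS}, and a qualitative Euclidean form of non-concentration is contained in \cite{DPR}. From \cite{HZ,LMM} we take the principle that the entropy gained across scales is paid for by the variance of the averaged coefficients. Our implementation is different, because we have no smoothing flow that commutes with the operator up to explicit terms, and because the bound on the Hessian forces us to allow an error measure with no ellipticity.

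The second idea replaces the $W^{3,\e}$ estimate of \cite{CS,ASS}. We subtract from $u$ its best second order approximation in a ball and apply (ii) to the difference. At most points the rescaled error becomes small at a smaller scale, and the $W^{2,\e}$ estimate controls it at the remaining points. A small moment of the error therefore decays geometrically.

\subsection{Outline of the Paper} Section \ref{sec:prelim} fixes notation and reduces matters to free vector fields. Adjoint measures are studied in Section \ref{sec:adjoint}. Section \ref{sec:growth} contains the barrier, the growth lemma and the $W^{2,\e}$ estimate, which we improve in Section \ref{sec:expansion}. Sections \ref{sec:partial} and \ref{sec:boundary} treat interior and boundary regularity.

\section{Setup and Preliminaries}\label{sec:prelim}

A curve $\Gamma:[0,r]\to O$ is \emph{admissible} if $\Gamma'=\sum_ih_iX_i(\Gamma)$ with $|h|\le1$ almost everywhere. The distance $d(z,w)$ is the infimum of $r$ over such curves from $z$ to $w$, and $B_r(z)$ denotes an open $d$-ball. Locally $d(z,w)\le C|z-w|^{1/s}$. We write $u\in C^{2,\alpha}_X$ if $X_iu$ and $X_iX_ju$ exist as derivatives along integral curves and, together with $u$, are $\alpha$-H\"older continuous for $d$.

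\begin{Definition}
For an admissible curve $\Gamma:[0,r]\to\Omega$ starting at $z$, a vector $p\in\R^m$ and a matrix $H\in\R^{m\times m}$, put
\[
\mathcal R(\Gamma)=u(\Gamma(r))-u(z)-\sum_ip_i\int_0^rh_i\,dt-\sum_{i,j}H_{ij}\int_0^r\!\!\int_0^th_i(t')h_j(t)\,dt'dt .
\]
For $\kappa\in[0,1)$, let $\Psi_\kappa u(z)$ be the infimum of those $L$ for which some $(p,H)$ with $|p|+|H|\le L$ satisfies $|\mathcal R(\Gamma)|\le Lr^{2+\kappa}$ for all $\Gamma$. We call $u$ \emph{twice differentiable} at $z$ if $\mathcal R(\Gamma)=o(r^2)$, uniformly in $\Gamma$, for some $(p,H)$.
\end{Definition}

Solutions are continuous and are understood in the viscosity sense \cite{CIL}. For smooth $\varphi$ we abbreviate $F[\varphi]=F(D_X^2\varphi,\nabla_X\varphi,\cdot)$. Given a constant $f\ge0$, we write $u\in\overline S(f)$ if
\[
\M^-(D_X^2u)-K|\nabla_Xu|\le f,
\]
and $u\in S(f)$ if both $u$ and $-u$ belong to $\overline S(f)$. If $u$ solves \eqref{eq}, then $u-\varphi\in S(\sup|F[\varphi]|)$ by \eqref{F1}.

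\subsection{Reduction to Free Vector Fields}
We may assume $s\ge2$. By the lifting theorem of Rothschild and Stein \cite{RS}, near any point one can add variables $y$ and find fields $\tilde X_i=X_i+\sum_lb_{il}(z,y)\partial_{y_l}$ on an open subset of $\R^N$ which are free up to step $s$ and whose commutators of length at most $s$ span $\R^N$.

If $u$ is a supersolution, then $\tilde u(z,y)=u(z)$ is a supersolution of the lifted equation. Indeed, let $\varphi$ touch $\tilde u$ from below at $(z_0,y_0)$, and put $\varphi_\e=\varphi-\e|y-y_0|^2$. By the implicit function theorem, the local maximum $\psi(z)=\max_y\varphi_\e(z,y)$ is smooth near $z_0$. It touches $u$ from below and $\varphi_\e$ from above. Hence $\nabla_{\tilde X}\varphi_\e=\nabla_X\psi$ and $D^2_{\tilde X}\varphi_\e\le D_X^2\psi$ at the contact point, and we let $\e\to0$. Subsolutions are treated in the same way.

Short admissible curves lift and project with the same control $h$. So \eqref{F1}--\eqref{F3} and the non-characteristic condition pass to the lifted problem. Expansions along curves and $C^{2,\alpha}$ regularity hold for $\tilde u$ at $(z,y)$ exactly when they hold for $u$ at $z$. By Fubini's theorem and a finite covering, it is enough to prove Theorems \ref{W2e}, \ref{W2k}, \ref{partial} and \ref{bdry} locally for the lifted fields. These four theorems are stated for the original fields. \emph{In all other statements, and in all proofs, the $X_i$ are free up to step $s$ near a point $z_*\in\R^N$.}

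Let $\G=(\R^N,\circ,\delta_r)$ be the free Carnot group of step $s$ with left-invariant generators $Y_1,\dots,Y_m$ and homogeneous dimension $Q$. We use exponential coordinates $\xi=(\xi_I)$ for a basis of commutators $Y_I$, and put $\xi'=(\xi_1,\dots,\xi_m)$. Let $d_\G$ be the distance of $\G$, $\|\xi\|=d_\G(0,\xi)$ and $U_r=\{\|\xi\|<r\}$. The Euclidean norm is $|\xi|$. Define
\[
\Phi_{z,r}(\xi)=\exp\Big(\sum_Ir^{|I|}\xi_IX_I\Big)z,\qquad X_i^{z,r}=\Phi_{z,r}^*(rX_i).
\]
On any bounded set, $\Phi_{z,r}$ is a diffeomorphism for small $r$. The approximation theorem of \cite{RS} gives
\begin{equation}\label{approx}
X_i^{z,r}=Y_i+O(r),\qquad|\det D\Phi_{z,r}|=r^Q\jmath(z)(1+O(r))\qquad\text{in }C^\infty_{\rm loc}(\G),
\end{equation}
uniformly for $z$ near $z_*$, with $\jmath$ smooth and positive. Consequently (see \cite{NSW,Bel})
\begin{equation}\label{dist}
r^{-1}d(\Phi_{z,r}(\xi),\Phi_{z,r}(\zeta))\to d_\G(\xi,\zeta)\qquad\text{as }r\to0,
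\end{equation}
uniformly in $z$ and locally uniformly in $\xi,\zeta$.

A constant is \emph{structural} if it depends only on the vector fields near $z_*$ and on $\lambda,\Lambda,K,\alpha$. From now on all points are close to $z_*$, and all radii are below a structural constant which we decrease when necessary. In particular,
\[
\tfrac12r\|\xi\|\le d(z,\Phi_{z,r}(\xi))\le2r\|\xi\|,\qquad|B_r(z)|\approx r^Q.
\]
Transplanting a fixed cutoff by $\Phi_{z,r}$ produces a \emph{bump on $B_r(z)$}. This is a function $\chi\in C_c^\infty(B_r(z))$ with $0\le\chi\le1$, $\chi=1$ on $B_{r/10}(z)$ and $r|\nabla_X\chi|+r^2|X^2\chi|\le C$.

We will use Kohn's subelliptic estimate \cite{Kohn}. Let $\mathcal L=\sum_{j=1}^mZ_j^2+Z_0+c$, where the smooth real fields $Z_1,\dots,Z_m$ satisfy H\"ormander's condition. For $t,t'\in\R$, cutoffs $\chi,\chi'$ with $\chi'=1$ near the support of $\chi$, and any distribution $T$,
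\begin{equation}\label{kohn}
\|\chi T\|_{H^t}\le C\big(\|\chi'\mathcal LT\|_{H^t}+\|\chi'T\|_{H^{t'}}\big).
\end{equation}
The constant depends on $\mathcal L$ only through bounds for finitely many derivatives of the coefficients and a lower bound in the bracket condition; see also \cite[Section 2.4]{Street1} and \cite[Chapter 5]{BB}. It is therefore uniform along sequences of operators that converge in $C^\infty$ to such an $\mathcal L$.

\subsection{Second Order Polynomials}
Let $\Po_\G$ be the space of polynomials on $\G$ of homogeneous degree at most $2$. Let $\Po=\{\pi\circ\Phi_{z_*,1}^{-1}:\pi\in\Po_\G\}$, with a fixed norm $\|\cdot\|$. For smooth $P$, let $T_zP\in\Po_\G$ be the Taylor polynomial of $P\circ\Phi_{z,1}$ at $0$. Its terms of degree less than $2$ are $P(z)+\nabla_XP(z)\cdot\xi'$. The map $T_z:\Po\to\Po_\G$ is an isomorphism at $z_*$, and hence near $z_*$. By Taylor's formula,
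\begin{equation}\label{taylor}
r^{-2}P\circ\Phi_{z,r}=r^{-2}(T_zP)\circ\delta_r+O(r\|P\|)\qquad\text{in }C^\infty_{\rm loc}(\G).
\end{equation}
Thus for every $\pi\in\Po_\G$ there is $P\in\Po$ with $\|P\|\le C\|\pi\|$ and $r^{-2}P\circ\Phi_{z,r}=\pi+O(r\|\pi\|)$. Since all norms on $\Po_\G$ are equivalent, \eqref{taylor} also gives
\begin{equation}\label{inverse}
\sup_{B_r(z)}|P|\approx|P(z)|+r|\nabla_XP(z)|+r^2\|P\|\qquad\text{for }P\in\Po.
\end{equation}

\begin{Lemma}\label{campanato}
Let $\theta,\beta\in(0,1)$ and $r_k=\theta^kr$. Suppose $P_k\in\Po$ and $|u-P_k|\le Lr_k^{2+\beta}$ in $B_{r_k}(z)$ for all $k\ge0$. Then there is $P_z\in\Po$ with
\[
\|P_z-P_0\|\le CLr^\beta,\qquad|u-P_z|\le CL\,d(z,\cdot)^{2+\beta}\quad\text{in }B_r(z),
\]
where $C$ also depends on $\theta,\beta$. If such expansions hold on an open set, with the same $L,r$ and with $\|P_z\|$ bounded, then $u$ is locally $C^{2,\beta}_X$ there and $X^2u(z)=X^2P_z(z)$.
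\end{Lemma}

\begin{proof}
For the first claim, apply \eqref{inverse} to $P_{k+1}-P_k$ and sum the geometric series. For the second, note that $\nabla_Xu(z)=\nabla_XP_z(z)$. If $t=d(z,w)$ is small, then $|P_z-P_w|\le CLt^{2+\beta}$ in $B_t(w)$. By \eqref{inverse}, $|\nabla_Xu(w)-\nabla_XP_z(w)|\le CLt^{1+\beta}$ and $\|P_z-P_w\|\le CLt^\beta$.
\end{proof}

For $P\in\Po$ and $(p,H)=(\nabla_XP(z),X^2P(z))$, the remainder $\mathcal R(\Gamma)$ of $P$ is $O(\|P\|r^3)$. Hence
\begin{equation}\label{toPsi}
\|P\|\le L,\quad|u-P|\le L\,d(z,\cdot)^{2+\kappa}\text{ in }B_R(z)\quad\Longrightarrow\quad\Psi_\kappa u(z)\le C_R(L+\sup|u|).
\end{equation}

\section{Non-Concentration of Adjoint Measures}\label{sec:adjoint}

The goal of this section is the following estimate, in which $\|\cdot\|$ is the total variation. Note that the error measure $\sigma$ has no sign and no symmetry.

\begin{Theorem}\label{adjoint}
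Let $\mu$ be a non-negative measure, $\nu$ a signed measure and $\sigma$ an $\R^{m\times m}$-valued measure, all finite and supported in $\overline{B_R(z_0)}$. Let $A$ be Borel with values in $M_m(\lambda,\Lambda)$, and suppose
\begin{equation}\label{adj}
\int\tr(AD_X^2\varphi)\,d\mu+\int X^2\varphi:d\sigma=R^{-2}\int\varphi\,d\nu\qquad\text{for all smooth }\varphi.
\end{equation}
There is a structural constant $C$ such that, if $E\subset\overline{B_R(z_0)}$ is compact and $|E|\le\delta R^Q$ with $0<\delta<\frac12$, then
\[
\mu(E)\le C\|\sigma\|+\frac{C}{\log(1/\delta)}\big(\|\mu\|+\|\sigma\|+\|\nu\|\big).
\]
\end{Theorem}

We measure the distance from a measure to the constants by a variant of Tolsa's $\alpha$-numbers \cite{Tolsa}. Put $\ell=N+4$. For a distribution $T$ on $U_1$ define
\begin{gather*}
\|T\|_*=\sup\{|\langle T,\psi\rangle|:\psi\in C_c^\infty(U_1),\ \|\psi\|_{C^\ell}\le1\},\\
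e(T)=\min_{c\in\R}\|T-c\|_*,\qquad J(T)=e(T)^2/\|T\|_*,\qquad J(0)=0.
\end{gather*}
Then $J(T)\le\|T\|_*$, and $J$ is continuous for this norm. Let $T_\theta=T\circ\delta_\theta$, so that $\|T_\theta\|_*\le C_\theta\|T\|_*$.

Let $\mathcal A$ be the compact set of matrices $a\in\R^{m\times m}$ with $|a|\le m\Lambda+1$ whose symmetric part is at least $\frac\lambda2I$. For $a\in\mathcal A$ put $L_a^{z,r}=\sum a_{ij}X_i^{z,r}X_j^{z,r}$. Estimate \eqref{kohn} applies to the adjoint of this operator.

\begin{Lemma}\label{decay}
Fix $c_0\in(0,\frac12)$. For every sufficiently small $\theta$ there are $C,\kappa_0>0$ such that the following holds for every finite measure $\mu\ge0$ on $U_1$ with $M=\|\mu\|_*>0$.
\begin{itemize}
\item[(a)] If $\mu(U_{c_0})\le\kappa_0M$, then $J(\mu_\theta)\le\frac12J(\mu)$.
\item[(b)] If $a\in\mathcal A$ and $|\int L_a^{z,r}\varphi\,d\mu|\le b\|\varphi\|_{C^3}$ for all $\varphi\in C_c^\infty(U_{c_0})$, then
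\[
J(\mu_\theta)\le\tfrac12J(\mu)+C\min\{M,b^2/M\}+Cr^2M.
\]
\end{itemize}
\end{Lemma}

\begin{proof}
By homogeneity we take $M=1$.

(a) Let $c$ be optimal for $e(\mu)$. Testing with a fixed function supported in $U_{c_0}$ gives $|c|\le C(e(\mu)+\kappa_0)$, while $1\le e(\mu)+C|c|$. So $J(\mu)\ge1/C$ for small $\kappa_0$. On the other hand $J(\mu_\theta)\le\theta^{-Q}\kappa_0$.

(b) Since $J(\mu_\theta)\le C_\theta$, it suffices to prove $J(\mu_\theta)\le\frac12e(\mu)^2+C(b+r)^2$. Suppose this fails for a given $\theta$. Then there are $\mu_k,a_k,z_k,r_k,b_k$ with
\begin{equation}\label{contra}
J((\mu_k)_\theta)\ge\tfrac12\e_k^2,\qquad\text{where }\e_k^2=e(\mu_k)^2+k(b_k+r_k)^2.
\end{equation}
The $\e_k$ are bounded, so $r_k\to0$. Let $c_k$ be optimal for $e(\mu_k)$. Along a subsequence, $a_k\to a$, $c_k\to c$ and $\e_k\to\e$. Put $T_k=(\mu_k-c_k)/\e_k$ and $L_k=L^{z_k,r_k}_{a_k}$, so that $\|T_k\|_*\le1$. The $Y_i$ are divergence free, so \eqref{approx} gives
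\[
|\langle T_k,L_k\varphi\rangle|\le C\frac{b_k+r_k}{\e_k}\|\varphi\|_{C^3}\le Ck^{-1/2}\|\varphi\|_{C^3}.
\]
Thus $L_k^*T_k\to0$ in $H_{\rm loc}^{-N-3}(U_{c_0})$. By \eqref{kohn}, $T_k$ is bounded in this space, and a subsequence converges in $H_{\rm loc}^{-\ell}(U_{c_0})$ to some $T$. In particular $\|(T_k)_\theta-T_\theta\|_*\to0$. The limit solves $\sum a_{ij}Y_jY_iT=0$, so $\|T\|_{C^2(U_{c_0/2})}\le C$ by \eqref{kohn}. In the rest of the proof, constants do not depend on $\theta$.

Suppose first that $\e=0$. Then $\|(\mu_k)_\theta\|_*\to\|c\|_*=1$ and $e((\mu_k)_\theta)/\e_k\to e(T_\theta)\le C\theta$. This contradicts \eqref{contra} if $\theta$ is small.

Suppose now that $\e>0$. The function $w=c+\e T$ is non-negative, and $J(w_\theta)\ge\e^2/2$. We claim that $|\nabla w|^2\le C\e^2w$ in $U_{c_0/4}$. If $\e$ is below a small structural constant, then $w\ge1/C$ and the claim is clear. Otherwise $\|w\|_{C^2(U_{c_0/2})}\le C\e\le C'\e^2$, and we use the elementary interior inequality $|\nabla w|^2\le C\|w\|_{C^2}\,w$ for non-negative functions.

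It follows that $|\sqrt w-\sqrt{w(0)}|\le C_1\theta\e$ in $U_\theta$. If $\sqrt{w(0)}\ge2C_1\theta\e$, then $e(w_\theta)\le C\theta\e\sqrt{w(0)}$ and $\|w_\theta\|_*\ge w(0)/C$. If not, then $\|w_\theta\|_*\le C\theta^2\e^2$. In both cases $J(w_\theta)\le C\theta^2\e^2$, which is again a contradiction for small $\theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{adjoint}]
Put $\bar\mu=\mu+|\sigma|$ and normalize $\|\bar\mu\|+\|\nu\|=R^Q$. Write $A\mu+\sigma=\bar A\bar\mu$, so that $|\bar A|\le m\Lambda+1$. There is a structural $\kappa_1>0$ such that the $\bar\mu$-average of $\bar A$ over a set $S$ of positive measure lies in $\mathcal A$ whenever $|\sigma|(S)\le\kappa_1\bar\mu(S)$.

\emph{Step 1: the variance of the coefficients.} We use the adjacent dyadic systems of Hyt\"onen and Kairema \cite[Section 4]{HK}. There are $\vartheta\in(0,1)$ and finitely many nested sequences of Borel partitions, whose cubes of generation $j$ have diameter at most $C\vartheta^j$, with the following property. Every ball of radius $t$ lies in a cube of one of the systems, whose generation $j$ depends only on $t$ and satisfies $\vartheta^j\approx t$. The constants depend only on the doubling constant.

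Choose $c_0$ so small that the cube containing $B_{2c_0r}(x)$ lies in $B_{r/100}(x)$. Then fix $\theta<\min\{\vartheta^2,10^{-3}\}$ as in Lemma \ref{decay}, and put $r_k=\theta^kR$. Let $j(k)$ be the generation associated with the radius $2c_0r_k$. In each system let $A_j$ be the conditional expectation of $\bar A$ on generation $j$ with respect to $\bar\mu$, and put
\[
w_k=\sum_{\text{systems}}\ \sum_{j\ge j(k)}\vartheta^{j-j(k)}|A_{j+1}-A_j|.
\]
Martingale differences are orthogonal, so the Cauchy--Schwarz inequality gives
\begin{equation}\label{carleson}
\sum_k\int w_k^2\,d\bar\mu\le CR^Q.
\end{equation}
Let $S$ be a cube of generation $j(k)$ and $a$ the average of $\bar A$ over $S$. If $\psi$ has $d$-Lipschitz constant at most $1/r_k$, then
\begin{equation}\label{freeze}
\Big|\int_S\psi\,(\bar A-a)\,d\bar\mu\Big|\le C\int_Sw_k\,d\bar\mu.
\end{equation}
To see this, expand $\bar A-a$ in the differences $A_{j+1}-A_j$. Each has mean zero on the cubes of generation $j$, and on such a cube $\psi$ oscillates by at most $C\vartheta^{j-j(k)}$.

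\emph{Step 2: a square function estimate.} Let $Z$ be the set of $y\in E$ such that
\[
|\sigma|(B_{r_k/50}(y))\le\kappa_2\,\bar\mu(B_{r_k/10}(y))\qquad\text{for all }k\ge0,
\]
where $\kappa_2$ is a small structural constant. By the Vitali covering lemma,
\begin{equation}\label{badset}
\bar\mu(E\setminus Z)\le\|\sigma\|/\kappa_2.
\end{equation}
Put $Z_k=\{x:d(x,Z)<r_k/100\}$. Let $\mu^{x,k}$ be the pull-back of $r_k^{-Q}\bar\mu$ to $U_1$ by $\Phi_{x,r_k}$, so that $(\mu^{x,k})_\theta=\mu^{x,k+1}$. Denote its norm $\|\cdot\|_*$ by $M_k(x)$, and its numbers $e,J$ by $e_k(x),J_k(x)$. We have
\[
C^{-1}\bar\mu(B_{r_k/4}(x))\le r_k^QM_k(x)\le\bar\mu(B_{2r_k}(x)),\qquad\text{so}\quad\int M_k\,dx\le CR^Q.
\]

Let $x\in Z_k$, and let $S$ be the cube that contains $B_{2c_0r_k}(x)$. The definition of $Z$ gives $|\sigma|(S)\le\kappa_2\bar\mu(B_{r_k/4}(x))\le C\kappa_2r_k^QM_k(x)$. If $\bar\mu(S)\le\kappa_0r_k^QM_k(x)$, then Lemma \ref{decay}(a) applies. Otherwise $|\sigma|(S)\le\kappa_1\bar\mu(S)$ for small $\kappa_2$, so the average $a$ of $\bar A$ over $S$ lies in $\mathcal A$. In this case we insert $\varphi\circ\Phi_{x,r_k}^{-1}$ in \eqref{adj} and use \eqref{freeze}. This shows that Lemma \ref{decay}(b) applies with
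\[
b=Cr_k^{-Q}\Big(\int_Sw_k\,d\bar\mu+\theta^{2k}|\nu|(S)\Big).
\]
Now $\min\{M,(b_1+b_2)^2/M\}\le2b_1^2/M+2b_2$. By the Cauchy--Schwarz inequality, in both cases (and trivially if $M_k(x)=0$)
\[
J_{k+1}(x)\le\tfrac12J_k(x)+Cr_k^{-Q}\Big(\int_{B_{r_k}(x)}w_k^2\,d\bar\mu+\theta^{2k}|\nu|(B_{r_k}(x))\Big)+Cr_k^2M_k(x).
\]
We integrate over $Z_k\supset Z_{k+1}$, sum in $k$ and use \eqref{carleson}. The result is
\begin{equation}\label{square}
\sum_k\int_{Z_k}J_k\,dx\le CR^Q.
\end{equation}

\emph{Step 3: smoothing.} Let $\zeta_1,\zeta_2,\dots$ be independent random points with a fixed smooth density that is compactly supported in $U_1$. The map $\phi_j(y)=\Phi_{y,r_j}(\zeta_j)$ is the time one flow of $\sum_Ir_j^{|I|}(\zeta_j)_IX_I$. It moves points by at most $2r_j$ and has Jacobian $1+O(r_j)$. In a chart $\Phi_{x,r_k}$ with $k<j$, this vector field is $O(\theta^{j-k})$ in $C^\infty_{\rm loc}$ by \eqref{approx}. These bounds are summable in $j$, so the infinite composition $\Pi_j=\phi_j\circ\phi_{j+1}\circ\cdots$ converges to a diffeomorphism. It moves points by at most $3r_j$, has Jacobian $1+O(r_j)$, and is bounded in $C^\ell$ in these charts.

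Let $p_k(\cdot,y)$ be the density of $\phi_{k+1}(y)$, and let $h_k$ be the density of $\mathbb E[(\Pi_{k+1})_\#\bar\mu]$. Then $p_k(x,y)=0$ unless $d(x,y)\le2r_{k+1}$, and
\[
h_k(x)=\int p_k(x,y)h_{k+1}(y)\,dy,\qquad\int p_k(x,y)\,dx=1,\qquad\int p_k(x,y)\,dy=1+O(r_k).
\]
Suppose $d(x,y)\le2r_{k+1}$. We have
\[
h_{k+1}(y)=\int\psi\,d\mu^{x,k},\qquad\psi(\xi)=r_k^Q\,\mathbb E\big[p_{k+1}\big(y,\Pi_{k+3}(\Phi_{x,r_k}(\xi))\big)\big].
\]
The function $\psi$ is supported in $U_{1/2}$. In the chart $\Phi_{x,r_k}$, the map $\phi_{k+2}$ is a smooth $O(r_k)$ perturbation of $\xi\mapsto\xi\circ\delta_{\theta^2}\zeta_{k+2}$. Hence $r_k^Qp_{k+1}$ is bounded in $C^\ell$ in this chart, and $\|\psi\|_{C^\ell}\le C$. The bounds on the Jacobians give $\int\psi\,d\xi=(1+O(r_k))/\jmath(x)$. So, if $c$ is optimal for $e_k(x)$ and $o=e_k(x)+r_kM_k(x)$, then
\begin{equation}\label{local}
h_{k+1}(y)\le CM_k(x),\qquad\Big|h_{k+1}(y)-\frac c{\jmath(x)}\Big|\le Co,\qquad C|c|\ge M_k(x)-e_k(x).
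\end{equation}

\emph{Step 4: entropy.} Let $\Xi(t)=(1+t)\log(1+t)-t\ge0$. Fix $x$, write $h=h_{k+1}$, and let $\langle\cdot\rangle$ be the average in $y$ with weight $p_k(x,y)$. Since $\Xi''(t)\le1/t$,
\[
\langle\Xi(h)\rangle-\Xi(\langle h\rangle)\le\Big\langle h\log\frac h{\langle h\rangle}\Big\rangle\le\frac{\langle(h-\langle h\rangle)^2\rangle}{\langle h\rangle}.
\]
By \eqref{local}, the right side is always at most $CM_k(x)$. If $o$ is a small multiple of $M_k(x)$, then $\langle h\rangle\ge M_k(x)/C$ and the numerator is at most $Co^2$. In either case the right side is at most $Co^2/M_k(x)$. Using also $\Xi(bt)\le b^2\Xi(t)$ for $b\ge1$, we get
\[
\int p_k(x,y)\,\Xi(h_{k+1}(y))\,dy\le(1+Cr_k)\,\Xi(h_k(x))+CJ_k(x)+Cr_k^2M_k(x).
\]
If $y\in Z_{k+1}$, then $p_k(\cdot,y)$ is supported in $Z_k$. Integration over $x\in Z_k$ therefore gives
\[
\int_{Z_{k+1}}\Xi(h_{k+1})\le(1+Cr_k)\int_{Z_k}\Xi(h_k)+C\int_{Z_k}J_k+Cr_k^2R^Q.
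\]
Since $h_0\le C$, \eqref{square} shows that $\int_{Z_k}\Xi(h_k)\le CR^Q$ for all $k$. Finally $\Pi_{k+1}(Z)\subset Z_k$. Splitting according to whether $h_k\le\delta^{-1/2}$, we find
\[
\bar\mu(Z)\le\int_{Z_k}h_k\le\delta^{-1/2}|Z_k|+\frac{CR^Q}{\log(1/\delta)}.
\]
As $E$ is compact, $\lim_k|Z_k|\le|E|\le\delta R^Q$. Together with \eqref{badset}, this proves the theorem.
\end{proof}

\section{Growth Lemma for Contact Sets}\label{sec:growth}

We now turn Theorem \ref{adjoint} into a barrier.

\begin{Proposition}\label{HB}
There is a structural $C_0$, and for each $\eta\in(0,1)$ a $\delta>0$, with the following property. If $E\subset\overline{B_R(z_0)}$ is compact and $|E|\le\delta R^Q$, then some smooth $\varphi$ satisfies
\[
|\varphi|\le\eta R^2,\qquad|X^2\varphi|\le C_0,\qquad\M^-(D_X^2\varphi)\ge\mathbf 1_E-\eta\qquad\text{in }\overline{B_R(z_0)}.
\]
\end{Proposition}

\begin{proof}
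Put $B=\overline{B_R(z_0)}$. In the space $C(B)\times C(B;\R^{m\times m})\times C(B\times M_m(\lambda,\Lambda))$, consider the subspace of triples
\[
\big(R^{-2}\varphi,\ X^2\varphi,\ (z,A)\mapsto\tr(AD_X^2\varphi(z))\big),\qquad\varphi\text{ smooth}.
\]
Consider also the set of $(v_1,v_2,v_3)$ with $|v_1|<\eta$, $|v_2|<C_0$ and $v_3(z,A)>\mathbf 1_E(z)-\eta$ everywhere. This set is convex and non-empty. It is open because $\mathbf 1_E$ is upper semicontinuous.

Suppose the two sets are disjoint. By the Hahn--Banach theorem, a non-zero triple of measures $(-\nu,\sigma,\pi)$ vanishes on the first and is positive on the second. Necessarily $\pi\ge0$. Let $\mu$ be its marginal on $B$, and let $A(z)\in M_m(\lambda,\Lambda)$ be the barycenter of its conditional measure at $z$. Then \eqref{adj} holds. Taking the infimum over the open set gives
\[
\mu(E)\ge\eta\|\mu\|+C_0\|\sigma\|+\eta\|\nu\|.
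\]
This contradicts Theorem \ref{adjoint} if $C_0=C+1$ and $C/\log(1/\delta)<\eta$.
\end{proof}

\begin{Lemma}\label{barrier}
There are structural constants $\tau_0,C,\delta>0$ with the following property. Let $E\subset\overline{B_r(z)}$ be compact with $|E|\le\delta r^Q$. Then there are a compact set $D$ with $B_{10r}(z)\subset D\subset B_{\tau_0r}(z)$ and a smooth function $\psi$ such that
\begin{itemize}
\item[(i)] $r^{-2}|\psi|+r^{-1}|\nabla_X\psi|+|X^2\psi|\le C$ in $D$;
\item[(ii)] $\psi>0$ in $B_{10r}(z)$ and $\psi<0$ on $\partial D$;
\item[(iii)] $\M^-(D_X^2\psi)\ge1$ in $E\cup(D\setminus B_r(z))$.
\end{itemize}
\end{Lemma}

\begin{proof}
We first build a subsolution on $\G$, in the spirit of Bony's propagation argument \cite{Bony}. Let $\mathcal C$ be the set of non-negative $w\in C_c^\infty(\G)$ with $\M^-(D_Y^2w)>0$ in $\{w>0\}\setminus U_{1/2}$. It is closed under addition, because $\M^-$ is superadditive and $D_Y^2w\ge0$ where $w=0$. The set $W=\bigcup_{w\in\mathcal C}\{w>0\}$ contains $U_{1/2}$. We claim that it is invariant under the flows of $\pm Y_i$.

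Let $w_0\in\mathcal C$, $w_0(\xi^0)>0$ and $T>0$. Write the points of $\G$ uniquely as $y\circ\exp(\pm tY_i)$ with $y_i=\xi_i^0$. Put
\[
\phi=2-t/T-|y-\xi^0|^2/\e^2,\qquad w_1=\chi(t)\,e^{-a/\phi}\,\mathbf 1_{\{\phi>0\}},
\]
where the cutoff $\chi$ vanishes for $t\le-\e$ and equals $1$ for $t\ge0$. For small $\e$, the part of the support of $w_1$ where $t\le0$ is a compact subset of $\{w_0>0\}$. On the bounded set $\{t\ge0,\ \phi>0\}$ we have $|\nabla_Y\phi|\ge1/T$ and
\[
D_Y^2w_1=a\phi^{-2}e^{-a/\phi}\Big(D_Y^2\phi+\frac{a-2\phi}{\phi^2}\nabla_Y\phi\otimes\nabla_Y\phi\Big).
\]
So $\M^-(D^2_Yw_1)>0$ there if $a$ is large. Hence $w_1+Lw_0\in\mathcal C$ for large $L$, and this function is positive at $\xi^0\circ\exp(\pm TY_i)$. The claim follows, and $W=\G$ by Chow's theorem. By compactness, some $w\in\mathcal C$ satisfies $w\ge3$ on $U_{20}$.

Choose $\tau_0$ so that $w$ is supported in $U_{\tau_0/2}$. Put $D=\Phi_{z,r}(\{w\ge1\})$ and $\psi_0=r^2(w-2)\circ\Phi_{z,r}^{-1}$. By \eqref{approx} there are $c,C_1>0$ with $\M^-(D_X^2\psi_0)\ge2c$ in $D\setminus B_r(z)$ and $\M^-(D_X^2\psi_0)\ge-C_1$ in $D$. Let $\varphi$ be given by Proposition \ref{HB} in $B_{2\tau_0r}(z)$, and set
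\[
\psi=c^{-1}\big(\psi_0+(C_1+2c)\varphi\big).
\]
Then (ii) and (iii) hold if $\eta$ is small. For (i), note that $|\nabla_X\varphi|\le Cr$ in $D$, by interpolation along the integral curves of the $X_i$.
\end{proof}

From now on $\tau=\tau_0+1$. Let $u$ be continuous in $B_{\tau R}(z_0)$. The \emph{contact set} $G_t$ is the relative closure of the set of points where $u=\varphi$ for some smooth $\varphi$ satisfying
\begin{equation}\label{test}
\varphi\le u,\qquad R^{-2}|\varphi|+R^{-1}|\nabla_X\varphi|+|X^2\varphi|\le t\qquad\text{in }B_{\tau R}(z_0).
\end{equation}

\begin{Theorem}[Growth Lemma]\label{growth}
There are structural constants $C$ and $\e_0\in(0,1)$ such that every non-negative $u\in\overline S(f)$ in $B_{\tau R}(z_0)$ satisfies
\[
|B_R(z_0)\setminus G_t|\le C\Big(\frac{t_0}t\Big)^{\e_0}R^Q\quad\text{for all }t>0,\qquad\text{where }t_0=R^{-2}\inf_{B_R(z_0)}u+f.
\]
\end{Theorem}

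\begin{proof}
We claim that, for a structural $L>1$ and all $t>f$, $z\in B_R(z_0)$ and $r\le R$,
\begin{equation}\label{claim}
G_t\cap B_{10r}(z)\neq\emptyset\quad\Longrightarrow\quad|G_{Lt}\cap\overline{B_r(z)}|>\delta r^Q.
\end{equation}
Suppose not, and apply Lemma \ref{barrier} to $E=G_{Lt}\cap\overline{B_r(z)}$. Let $\varphi$ satisfy \eqref{test} and touch $u$ at $z_1\in B_{10r}(z)$. For any $C_2>0$, the function $u-\varphi-C_2t\psi$ is negative at $z_1$ and positive on $\partial D$. It therefore attains its minimum $c$ over $D$ at an interior point $z_2$, and $-CC_2tr^2\le c<0$. If $\M^-(D_X^2\psi)(z_2)\ge1$, then the supersolution property gives
\[
C_2t-Ct-K(Rt+CC_2tr)\le f.
\]
This is impossible for a large structural $C_2$, because $r$ is small. Hence $z_2\in B_r(z)\setminus E$.

On the other hand, let $\chi$ be a bump on $B_{10r}(z)$. Then
\[
\varphi+\chi\,(C_2t\psi+c)\le\varphi+\chi\,(u-\varphi)\le u,
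\]
with equality at $z_2$. By Lemma \ref{barrier}(i), the left side satisfies \eqref{test} with $C_3t$ in place of $t$, and $C_3$ does not depend on $E$. For $L=C_3$ we get $z_2\in E$. This contradiction proves \eqref{claim}.

The rest is a covering argument, as in \cite{Savin}. Take a bump of radius $R$ centered at a minimum point of $u$ in $\overline{B_R(z_0)}$. Its largest multiple lying below $u$ touches $u$ at a point of its support. So $G_t$ meets $B_{2R}(z_0)$ for all $t>Ct_0$.

Fix such a $t$. For $x\in B_R(z_0)\setminus G_t$ let $\varrho=d(x,G_t)\le3R$. Move from $x$ along a geodesic toward $z_0$ by the distance $\min\{\varrho/7,d(x,z_0)\}$, and call the resulting point $z$. With $r=\varrho/8$, we have $\overline{B_r(z)}\subset B_R(z_0)\cap B_\varrho(x)$, and $B_{10r}(z)$ meets $G_t$. By \eqref{claim}, a fixed fraction of $B_\varrho(x)$ lies in $B_R(z_0)\cap G_{Lt}\setminus G_t$. The Vitali covering lemma gives
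\[
|B_R(z_0)\setminus G_{Lt}|\le(1-c)\,|B_R(z_0)\setminus G_t|
\]
with a structural $c>0$, and we iterate.
\end{proof}

\subsection{Applications to interior regularity}
Since $u\le tR^2$ on $G_t$, Theorem \ref{growth} contains the weak Harnack inequality. If $u\in S(f)$, we apply it to whichever of $u-\inf u$ and $\sup u-u$ is larger on half of $B_R(z_0)$. We obtain
\begin{equation}\label{holder}
\osc_{B_R(z_0)}u\le(1-c)\osc_{B_{\tau R}(z_0)}u+CR^2f,
\end{equation}
which is a scale-invariant H\"older estimate.

We will use this as follows. Suppose $r_k\to0$, $v_k\in S(f)$ and $|v_k|\le Cr_k^2$ in $B_{r_k}(z_k)$. By \eqref{holder} and \eqref{dist}, a subsequence of $r_k^{-2}v_k\circ\Phi_{z_k,r_k}$ converges locally uniformly in $U_{1/2}$. By \eqref{approx} and the stability of viscosity inequalities, the limit is in $S(f)$ for the fields $Y_i$. Note that our results apply to the $Y_i$ themselves, in which case $\Po=\Po_\G$.

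For second derivatives, define
\[
\Theta_Ru(z)=\inf\{t:\ |u-P|\le t\,d(z,\cdot)^2\text{ in }B_R(z)\text{ for some }P\in\Po\text{ with }\|P\|\le t\}.
\]

\begin{Proposition}\label{Theta}
Let $u\in S(f)$ be bounded in $B_{\tau R}(z_0)$, and put $t_0=R^{-2}\sup|u|+f$. Then
\[
|\{z\in B_R(z_0):\Theta_Ru(z)>t\}|\le C(t_0/t)^{\e_0}R^Q\qquad\text{for all }t>0.
\]
Moreover, for almost every $z\in B_R(z_0)$ there is $P\in\Po$ with $u-P=o(d(z,\cdot)^2)$.
\end{Proposition}

\begin{proof}
Let $\varphi$ obey the bounds in \eqref{test}, and let $z\in B_R(z_0)$. Choose $P\in\Po$ with $\|P\|\le Ct$ that has the same value and horizontal gradient as $\varphi$ at $z$. Integrating twice along geodesics gives $|\varphi-P|\le Ct\,d(z,\cdot)^2$ in $B_R(z)$.

Now let $t\ge t_0$, and suppose $z$ lies in the sets $G_t$ of both functions $\sup|u|\pm u$. Bounded sets of $\Po$ are precompact, so we find $P_1,P_2\in\Po$ of norm at most $Ct$, equal to $u$ at $z$, with
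\[
P_1-Ct\,d(z,\cdot)^2\le u\le P_2+Ct\,d(z,\cdot)^2\qquad\text{in }B_R(z).
\]
Their horizontal gradients at $z$ must agree, so $\Theta_Ru(z)\le Ct$. The first claim follows from Theorem \ref{growth}.

For the second claim, fix $t$ and let $E=\{\Theta_Ru\le t\}\cap B_R(z_0)$, with associated polynomials $P_z$. By \eqref{inverse}, $p(z)=\nabla_XP_z(z)$ is $d$-Lipschitz on $E$. Extend $p$ to a $d$-Lipschitz map. Its distributional horizontal gradient is bounded \cite{GN}. Let $z\in E$ be a density point of $E$ and a Lebesgue point of $\nabla_Xp$, and put
\[
V_r=r^{-2}(u-P_z)\circ\Phi_{z,r},\qquad q_r=r^{-1}(p-\nabla_XP_z)\circ\Phi_{z,r}.
\]
The maps $q_r$ are equicontinuous and vanish at $0$, and $X_i^{z,r}q_r$ tends to a constant in $L^1_{\rm loc}$. Hence $q_r$ converges locally uniformly to a linear function $q$ of $\xi'$. By \eqref{holder}, the $V_r$ have locally uniform subsequential limits on $\G$. Let $V$ be one of them.

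Given $\xi\in\G$, density provides $\xi_r\to\xi$ with $w_r=\Phi_{z,r}(\xi_r)\in E$. By \eqref{taylor} and \eqref{inverse}, a subsequence of $r^{-2}(P_{w_r}-P_z)\circ\Phi_{z,r}$ converges smoothly to a polynomial $\pi$. It satisfies $\nabla_Y\pi(\xi)=q(\xi)$ and $|V-\pi|\le t\,d_\G(\xi,\cdot)^2$. Thus $\nabla_YV=q$ everywhere.

Together with $V(0)=0$, this determines $V$, so the whole family $V_r$ converges. The same uniqueness shows that $V$ is homogeneous of degree $2$. It is smooth because $\sum Y_i^2V$ is constant, and hence $V\in\Po_\G$. The polynomial $P=P_z+T_z^{-1}V$ has the required property. We conclude by letting $t\to\infty$.
\end{proof}

In view of \eqref{toPsi}, we have proved the following for the original vector fields.

\begin{Theorem}\label{W2e}
There is $\e_0>0$, depending only on $X,\Omega,\lambda,\Lambda,K$, with the following property. If $u\in S(f)$ is bounded in $\Omega$, then $u$ is twice differentiable almost everywhere. For $\Omega'\Subset\Omega$ and $t>0$,
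\[
|\{z\in\Omega':\Psi_0u(z)>t\}|\le C\,\big(\|u\|_{L^\infty(\Omega)}+f\big)^{\e_0}\,t^{-\e_0},
\]
with $C$ independent of $u$, $f$ and $t$.
\end{Theorem}

\section{Improved Second Order Expansions}\label{sec:expansion}

In this section $u$ solves \eqref{eq}, and $F$ satisfies only \eqref{F1} and \eqref{F2}. Define
\[
[v]_{z,r}=\min_{P\in\Po}\Big(r^{-2}\sup_{B_r(z)}|v-P|+r^\alpha\|P\|\Big),\qquad\E(z,r)=[u]_{z,r}+r^\alpha.
\]
The term $r^\alpha\|P\|$ accounts for the oscillation of the coefficients, as the next lemma shows.

\begin{Lemma}\label{residual}
Let $P\in\Po$, $\e>0$ and $|u-P|\le\e r^2$ in $B_r(z)$. Then $|F[P]|\le f$ and $u-P\in S(f)$ in $B_r(z)$, where $f=C(\e+r^\alpha(1+\|P\|))$.
\end{Lemma}

\begin{proof}
Let $\chi$ be a bump on $B_r(z)$. The function $u-P-3\e r^2\chi$ has an interior minimum, and at that point $F[P]\le C\e$ by \eqref{F1}. Likewise $F[P]\ge-C\e$ at some point. By \eqref{F1} and \eqref{F2}, the oscillation of $F[P]$ in $B_r(z)$ is at most $Cr^\alpha(1+\|P\|)$.
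\end{proof}

Put $q=\e_0/2$ and $c_1=1/(8\tau)$. We write $\avg_B$ for the mean over $y\in B$.

\begin{Lemma}\label{moment}
Let $v\in S(1)$ and $|v|\le r^2$ in $B_r(z)$.
\begin{itemize}
\item[(a)] For every $\theta\le c_1$ we have $\avg_{B_{c_1r}(z)}[v]^q_{y,\theta r}\le C$.
\item[(b)] For every $\eta\in(0,c_1)$ there is $\theta_0>0$, independent of $v,z,r$, such that if $r\le\theta_0$, then $\avg_{B_{c_1r}(z)}[v]^q_{y,\theta r}\le\eta$ for some $\theta\in[\theta_0,\eta]$.
\end{itemize}
\end{Lemma}

\begin{proof}
We have $[v]_{y,\theta r}\le2\Theta_{c_1r}v(y)$. By Proposition \ref{Theta}, the functions $[v]^q_{y,\theta r}$ are uniformly bounded in weak $L^2$ for the normalized measure on $B_{c_1r}(z)$. This proves (a). It also shows that these functions are uniformly integrable. For (b) it is therefore enough, given $\eta'>0$, to find $\theta\in[\theta_0,\eta]$ such that $[v]_{y,\theta r}\le\eta'$ outside a subset of $B_{c_1r}(z)$ of measure $\eta'r^Q$.

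Suppose that for each $k$ there are $v_k$, $z_k$ and $r_k\le1/k$ for which no $\theta\in[1/k,\eta]$ has this property. A subsequence of $r_k^{-2}v_k\circ\Phi_{z_k,r_k}$ converges locally uniformly in $U_{1/2}$ to some $V\in S(1)$. By Proposition \ref{Theta} on $\G$, the function $V$ has a second order expansion almost everywhere. Hence there are a small $\theta\le\eta$ and a set $Z$ of arbitrarily small measure with the following property. For each $\xi\in U_{2c_1}\setminus Z$, some $\pi\in\Po_\G$ satisfies
\[
|V-\pi|\le\tfrac12\eta'\theta^2\qquad\text{on }\{d_\G(\xi,\cdot)<2\theta\}.
\]
Since $|V|\le1$, we have $\|\pi\|\le C_\theta$. Choose $P_k\in\Po$ with $\|P_k\|\le C_\theta$ and $r_k^{-2}P_k\circ\Phi_{z_k,r_k}=\pi+O(C_\theta r_k)$. With $y=\Phi_{z_k,r_k}(\xi)$, \eqref{dist} gives $[v_k]_{y,\theta r_k}\le\frac12\eta'+o(1)$, uniformly in $\xi$. This is a contradiction for large $k$.
\end{proof}

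\begin{Proposition}\label{excess}
There is a structural $\kappa\in(0,\alpha)$ such that, if $u$ solves \eqref{eq} in $B_{5R}(z_0)$, then
\[
\int_{B_R(z_0)}\ \sup_{0<r\le R}\big(r^{-\kappa}\E(z,r)\big)^q\,dz\le C_R\,(1+\sup|u|)^q.
\]
\end{Proposition}

\begin{proof}
Let $P$ be optimal for $[u]_{z,r}$. By Lemma \ref{residual}, the function $v=(u-P)/(C\E(z,r))$ satisfies the hypotheses of Lemma \ref{moment}. For $y\in B_{c_1r}(z)$ and $\theta\le c_1$,
\[
\E(y,\theta r)\le[u-P]_{y,\theta r}+(\theta r)^\alpha(1+\|P\|)\le C\E(z,r)\big([v]_{y,\theta r}+\theta^\alpha\big).
\]
Consequently
\begin{align}
\avg_{B_{c_1r}(z)}\E(y,\theta r)^q&\le C\,\E(z,r)^q&&\text{for every }\theta\le c_1,\label{every}\\
\avg_{B_{c_1r}(z)}\E(y,\theta r)^q&\le C\eta^{\alpha q}\,\E(z,r)^q&&\text{for some }\theta\in[\theta_0,\eta].\label{some}
\end{align}
Here $C$ does not depend on $\eta$.

The scale in \eqref{some} depends on $z$ and $r$, but \eqref{every} lets us pass to a fixed one. Put $\theta_1=c_1\theta_0$. For each $y\in B_{c_1r}(z)$, apply \eqref{every} in $B_{\theta r}(y)$ with the ratio $\theta_1/\theta\le c_1$, and average over $y$. By Fubini's theorem and \eqref{some},
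\[
\avg_{B_{c_1r/2}(z)}\E(y,\theta_1r)^q\le C\eta^{\alpha q}\,\E(z,r)^q.
\]
Integrate this over $z\in B_{t+r}(z_0)$, and fix $\eta$ small. We obtain
\[
\int_{B_t(z_0)}\E(z,\theta_1r)^q\,dz\le\frac12\int_{B_{t+r}(z_0)}\E(z,r)^q\,dz\qquad\text{for }t\le3R,\ r\le R.
\]
Iteration gives $\int_{B_R(z_0)}\E(z,\theta_1^kR)^q\,dz\le C_R2^{-k}(1+\sup|u|)^q$. Also $\E(z,r')\le C\E(z,r)$ for $\theta_1r\le r'\le r$. We choose $\kappa<\alpha$ with $\theta_1^{-\kappa q}<2$ and sum over $k$.
\end{proof}

Lemma \ref{campanato} and \eqref{toPsi} now give the following result for the original vector fields.

\begin{Theorem}\label{W2k}
Assume \eqref{F1} and \eqref{F2}. There are $\kappa,q>0$, depending only on $X,\Omega,\lambda,\Lambda,K,\alpha$, such that every bounded viscosity solution of \eqref{eq} satisfies
\[
\int_{\Omega'}(\Psi_\kappa u)^q\,dz\le C\big(1+\|u\|_{L^\infty(\Omega)}\big)^q\qquad\text{for }\Omega'\Subset\Omega,
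\]
with $C$ independent of $u$.
\end{Theorem}

\section{Interior Partial Regularity}\label{sec:partial}

From now on we also assume \eqref{F3}. We need a version of Savin's theorem on flat solutions \cite{Savin}. With \eqref{holder} available, the compactness proof in \cite{ASS,dPT} carries over.

\begin{Lemma}\label{improve}
Let $0<\beta\le\alpha$. There are $\theta,\eta\in(0,1)$ and $C$, depending on structural constants, $\beta$ and $\omega$, with the following property. Suppose $u$ solves \eqref{eq} in $B_r(z)$, and that $\e,r\le\eta$ and $P\in\Po$ satisfy
\[
|u-P|\le\e r^2\text{ in }B_r(z),\qquad r^\beta(1+\|P\|)\le\eta\e.
\]
Then some $P'\in\Po$ satisfies $\|P'-P\|\le C\e$ and $|u-P'|\le\theta^\beta\e(\theta r)^2$ in $B_{\theta r}(z)$.
\end{Lemma}

\begin{proof}
We choose $\theta$ and $C$ below. Suppose there are counterexamples $F_k,u_k,P_k,z_k,r_k,\e_k$ with $\eta=1/k$. By Lemma \ref{residual} and \eqref{holder}, a subsequence of
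\[
V_k=\e_k^{-1}r_k^{-2}(u_k-P_k)\circ\Phi_{z_k,r_k}
\]
converges locally uniformly in $U_{1/2}$ to some $V$ with $|V|\le1$. With respect to the fields $X_i^{z_k,r_k}$, the function $V_k$ solves the equation with operator
\[
\tilde F_k(H,p,\xi)=\e_k^{-1}F_k\big(D_X^2P_k(w)+\e_kH,\ \nabla_XP_k(w)+\e_kr_kp,\ w\big),\qquad w=\Phi_{z_k,r_k}(\xi).
\]
By \eqref{F1} and \eqref{F2},
\begin{equation}\label{frozen}
|\tilde F_k(H,p,\xi)-\tilde F_k(H,0,0)|\le C/k+Cr_k^\alpha(|H|+|p|).
\end{equation}
By Lemma \ref{residual}, $|\tilde F_k(0,0,0)|\le C$. Since $\e_k\to0$, \eqref{F3} shows that a subsequence of $\tilde F_k(H,0,0)$ converges locally uniformly to $\tr(AH)+b$, with $A\in M_m(\lambda,\Lambda)$ and $|b|\le C$.

Thus $\tr(AD_Y^2V)+b=0$ in the viscosity sense, and hence in the sense of distributions \cite{Ishii}. By \eqref{kohn}, the Taylor polynomial $\pi\in\Po_\G$ of $V$ satisfies $\|\pi\|\le C$ and $|V-\pi|\le C\theta^3$ in $U_{2\theta}$. Fix $\theta$ with $C\theta^3\le\frac12\theta^{2+\beta}$. Choose $P_k''\in\Po$ with $\|P_k''\|\le C$ and $r_k^{-2}P_k''\circ\Phi_{z_k,r_k}\to\pi$. Then $P'=P_k+\e_kP_k''$ satisfies the conclusion for large $k$, a contradiction.
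\end{proof}

\begin{Corollary}\label{flat}
In the setting of Lemma \ref{improve} there is $\e_*\in(0,\eta]$ with the following property. If $\e\le\e_*$, $r\le\eta$, $|u-P|\le\e r^2$ in $B_r(z)$ and $r^\beta(2+\|P\|)\le\eta\e$, then some $P_z\in\Po$ satisfies
\[
\|P_z-P\|\le C\e,\qquad|u-P_z|\le C\e r^{-\beta}d(z,\cdot)^{2+\beta}\quad\text{in }B_r(z).
\]
\end{Corollary}

\begin{proof}
Iterate Lemma \ref{improve} with $\theta^kr$ and $\theta^{k\beta}\e$. If $C\e_*\le1-\theta^\beta$, the norms of the polynomials stay below $\|P\|+1$, so the hypotheses persist. Lemma \ref{campanato} concludes the proof.
\end{proof}

\begin{Theorem}\label{partial}
Assume \eqref{F1}--\eqref{F3}, and let $u$ be a bounded viscosity solution of \eqref{eq}. Let $\Sigma\subset\Omega$ be the set of points that have no neighborhood in which $u\in C^{2,\alpha}_X$. There is $\gamma>0$, depending only on $X,\Omega,\lambda,\Lambda,K,\alpha$, such that for $\Omega'\Subset\Omega$
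\[
|\{z\in\Omega':d(z,\Sigma)<r\}|\le Cr^\gamma\qquad\text{for all }r>0.
\]
Here $C$ depends in addition on $\Omega'$, $\omega$ and $\|u\|_{L^\infty(\Omega)}$. In particular, $\Sigma$ has Euclidean Hausdorff dimension at most $n-\gamma/s$.
\end{Theorem}

\begin{proof}
Take $\beta=\alpha$ in Corollary \ref{flat}, and put $\eta_*=\eta\e_*/4$. Suppose $r\le\eta$ and $\E(y,r)<\eta_*$, with optimal polynomial $P$. For every $z\in B_{r/2}(y)$, the corollary applies in $B_{r/2}(z)$ with this $P$ and with $\e=\e_*$. By Lemma \ref{campanato}, $B_{r/2}(y)$ does not meet $\Sigma$. Therefore
\[
\{y:d(y,\Sigma)<r/2\}\subset\{y:\E(y,r)\ge\eta_*\}.
\]
By Proposition \ref{excess} and Chebyshev's inequality, the last set locally has measure at most $Cr^{\kappa q}$. The bound on the dimension follows from $d(z,w)\le C|z-w|^{1/s}$.
\end{proof}

\section{Regularity at the Non-Characteristic Boundary}\label{sec:boundary}

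Suppose that $\Omega=\{\rho>0\}$ near $z_*\in\partial\Omega$, with $\rho$ smooth. The point $z_*$ is \emph{non-characteristic} if $\nabla_X\rho(z_*)\ne0$. We follow the strategy of Silvestre and Sirakov \cite{SS}. In the model half-space, left translations take the place of Euclidean tangential translations.

\subsection{Expansion in a Vertical Half-Space}
Put $U_r^+=U_r\cap\{\xi_1>0\}$. In this subsection $S(f)$ refers to the fields $Y_i$, with no gradient term. Note that $Y_i\xi_1=\delta_{i1}$.

\begin{Proposition}\label{model}
Let $F_0=F_0(H)$ satisfy \eqref{F1} and $|F_0(0)|\le1$. Suppose that $V\in C(\overline{U_1^+})$ solves $F_0(D_Y^2V)=0$ in $U_1^+$, vanishes on $\{\xi_1=0\}$, and satisfies $|V|\le1$. Then there is an affine function $l(\xi')$, with coefficients bounded by $C$, such that
\[
|V(\xi)-\xi_1l(\xi')|\le C\|\xi\|^{2+\alpha_0}\qquad\text{in }U_1^+.
\]
The constants $C$ and $\alpha_0\in(0,1)$ depend only on $m,s,\lambda,\Lambda$.
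\end{Proposition}

\begin{proof}
\emph{Step 1: Krylov's estimate.} Let $W\in S(f)$ vanish on $\{\xi_1=0\}$, and let $\xi^0$ be a point of this hyperplane. For large $L$, the function
\begin{equation}\label{upper}
\xi_1-L\xi_1^2+|\xi-\xi^0|^2
\end{equation}
satisfies $\M^+(D_Y^2\,\cdot\,)\le-1$. On the boundary of $\{0<\xi_1<1/(2L),\ |\xi-\xi^0|<c\}$ it is non-negative, and it is bounded below by a positive constant off the flat part. By comparison, $|W|\le C(\sup|W|+f)\xi_1$ in smaller half-balls. Together with \eqref{holder}, this gives a H\"older estimate up to the flat boundary.

Now let $f=0$. We claim that, for some $c_W$ with $|c_W|\le C\sup|W|$,
\begin{equation}\label{krylov}
|W(\xi)-c_W\xi_1|\le C\sup|W|\,\|\xi\|^{1+\alpha_0}.
\end{equation}
By dilation and iteration, it is enough to show the following. If $0\le W\le\xi_1$ in $U_1^+$, then one of $W$ and $\xi_1-W$ is at least $c\xi_1$ in a fixed smaller half-ball.

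For large $L$, the function $\xi_1+L\xi_1^2-|\xi-\xi^0|^2$ is a strict subsolution. Fix small $c_2,h$ with $h+Lh^2\le c_2^2$. Then this function is non-positive on the boundary of $\{0<\xi_1<h,\ |\xi-\xi^0|<c_2\}$, except on the top. Let $D=\{\xi_1=h,\ |\xi|\le2c_2\}$. One of $W$ and $\xi_1-W$ is at least $\xi_1/2$ on half of a small ball centered at a point of $D$. By the weak Harnack inequality along a chain of balls, it is at least $c$ on all of $D$. Comparison with the subsolution, for each $|\xi^0|\le c_2$, gives the required lower bound.

\emph{Step 2: tangential derivatives.} Let $Z$ be an element of the Lie algebra with no $Y_1$ component and with $|Z|\le1$. Left translation by $\exp(tZ)$ preserves $\xi_1$ and the fields $Y_i$. So $V_t(\xi)=V(\exp(tZ)\circ\xi)-V(\xi)$ is a difference of two solutions, and it vanishes on $\{\xi_1=0\}$.

It follows that $V_t\in S(0)$. Indeed, $D_Y^2\varphi=\mathsf Y^TD^2\varphi\,\mathsf Y+\mathsf B\,D\varphi$ with smooth coefficients $\mathsf Y(\xi)$ and $\mathsf B(\xi)$. Doubling the variables with penalty $|\xi-\zeta|^2/\e$, as in \cite[Section 3]{CIL}, therefore produces only errors of size $|\xi-\zeta|^2/\e\to0$.

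Apply the H\"older estimate of Step 1 to $V$, and then repeatedly to the quotients $V_t/|t|^a$. By \cite[Lemma 5.6]{CC}, used along the orbits $t\mapsto\exp(tZ)\circ\xi$, each application raises $a$ by a fixed amount until $a=1$. Hence $|V_t|\le C|t|$ in a fixed smaller half-ball. By compactness, the derivative $\partial_ZV=\lim_{t\to0}V_t/t$ exists there. It is continuous, belongs to $S(0)$, and vanishes on $\{\xi_1=0\}$. By \eqref{krylov},
\[
\partial_ZV(\xi)=c(Z)\xi_1+O(|Z|\,\|\xi\|^{1+\alpha_0}),
\]
where $c(Z)$ is linear in $Z$ with bounded coefficients.

Write $\xi=\exp(Z)\circ\exp(\xi_1Y_1)$. The first layer of $Z$ is $(0,\xi_2,\dots,\xi_m)$, and its other components are $O(\|\xi\|^2)$. Integrating along the orbit from $\exp(\xi_1Y_1)$ to $\xi$, we find
\[
V(\xi)=V(\exp(\xi_1Y_1))+\xi_1\sum_{i=2}^mb_i\xi_i+O(\|\xi\|^{2+\alpha_0}),\qquad|b_i|\le C.
\]

\emph{Step 3: the normal direction.} By ellipticity there is $b_1$ with $|b_1|\le C$ such that $\pi=\xi_1\sum_{i=1}^mb_i\xi_i$ solves $F_0(D_Y^2\pi)=0$. Then $W=V-\pi\in S(0)$, and $W=w(\xi_1)+O(\|\xi\|^{2+\alpha_0})$ for a function $w$ with $w(0)=0$. Let $\hat\xi$ denote the coordinates other than $\xi_1$. For small $r$, consider
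\[
W_r(\xi)=r^{-2-\alpha_0}\big(W(\delta_r\xi)-w(r)\xi_1\big)\qquad\text{on }\{0\le\xi_1\le1,\ |\hat\xi|\le1\}.
\]
It belongs to $S(0)$, and it differs by at most $C_1$ from a function of $\xi_1$ that vanishes at $0$ and $1$.

The function $W_r-3C_1|\hat\xi|^2-L\xi_1(1-\xi_1)$ has no interior maximum if $L$ is large. Where $|\hat\xi|=1$, it is smaller than at the point of the axis with the same $\xi_1$. So its maximum is attained where $\xi_1\in\{0,1\}$, and is at most $C_1$. The same holds for $-W_r$, and hence $|W_r|\le C$. This means that
\[
|w(t)/t-w(r)/r|\le Cr^{1+\alpha_0}\qquad\text{for }r/2\le t\le r.
\]
Summing over dyadic scales gives $w(t)=b_0t+O(t^{2+\alpha_0})$ with $|b_0|\le C$. We take $l=b_0+\sum_ib_i\xi_i$.
\end{proof}

Rotations of the first layer extend to isometric automorphisms of $\G$. So the proposition holds in every half-space $\{\mathbf n\cdot\xi'>0\}$.

\subsection{General Domains}
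Let $z_*$ be non-characteristic. Let $\Po_0$ be the space of products $\rho\,l$, where $l$ is an affine function of $\xi'$ in the chart $\Phi_{z_*,1}$. For $z\in\partial\Omega$ near $z_*$ we have
\[
r^{-1}\rho\circ\Phi_{z,r}=\nabla_X\rho(z)\cdot\xi'+O(r)\qquad\text{in }C^\infty_{\rm loc}(\G).
\]
As in Section \ref{sec:prelim}, this has two consequences. First, for each affine $l$ there is $P\in\Po_0$ with $\|P\|\le C\|l\|$ and $r^{-2}P\circ\Phi_{z,r}=(\nabla_X\rho(z)\cdot\xi')\,l(\xi')+O(r\|l\|)$. Second, \eqref{inverse} holds for $P\in\Po_0$ with the supremum taken over $\Omega\cap B_r(z)$. Note also that for $y\in\overline\Omega$ near $z_*$, the set $\Omega\cap B_r(y)$ contains a ball of radius $cr$. One finds its center by following the field $\sum_i(X_i\rho)X_i$.

\begin{Lemma}\label{bexp}
Assume \eqref{F1} and \eqref{F2}, and let $0<\beta\le\alpha$ with $\beta<\alpha_0$. Let $u$ solve \eqref{eq} and vanish continuously on $\partial\Omega$ near $z_*$. There are $L,r_1>0$ such that for each $z\in\partial\Omega$ near $z_*$, some $P_z\in\Po$ satisfies
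\[
\|P_z\|\le L,\qquad|u-P_z|\le L\,d(z,\cdot)^{2+\beta}\quad\text{in }\Omega\cap B_{r_1}(z).
\]
\end{Lemma}

\begin{proof}
We claim that Lemma \ref{improve} holds at $z\in\partial\Omega$, with $\Po_0$ in place of $\Po$, with all balls intersected with $\Omega$, and \emph{without} the restriction $\e\le\eta$. We repeat its proof with three changes.

First, we apply the proof of Lemma \ref{residual} in a ball of radius $cr_k$ inside $\Omega\cap B_{r_k}(z_k)$. With the bound on the oscillation of $F_k[P_k]$, it gives $|F_k[P_k]|\le C\e_k$ in all of $\Omega\cap B_{r_k}(z_k)$.

Second, the functions $\rho_k=r_k^{-1}\rho\circ\Phi_{z_k,r_k}$ converge smoothly, along a subsequence, to $\mathbf n\cdot\xi'$ with $|\mathbf n|\approx1$. The barrier \eqref{upper}, with $\rho_k$ in place of $\xi_1$, gives $|V_k|\le C\rho_k$ locally. Together with \eqref{holder}, this shows that the $V_k$, extended by zero, have a locally uniform subsequential limit $V$.

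Third, \eqref{frozen} still holds, and the functions $\tilde F_k(\cdot,0,0)$ are equi-Lipschitz. So a subsequence converges to some $F_0$ satisfying \eqref{F1} and $|F_0(0)|\le C$. The limit $V$ solves $F_0(D_Y^2V)=0$ in $U_{1/2}\cap\{\mathbf n\cdot\xi'>0\}$ and vanishes on the flat boundary. Proposition \ref{model} gives $|V-(\mathbf n\cdot\xi')l|\le C\theta^{2+\alpha_0}$ in $U_{2\theta}\cap\{\mathbf n\cdot\xi'>0\}$. We fix $\theta$ with $C\theta^{\alpha_0}\le\frac12\theta^\beta$ and conclude as before.

Now iterate the claim, starting from $P=0$, $r=r_1$ and $\e=1+r_1^{-2}\sup|u|$. The norms of the polynomials stay below $C\e/(1-\theta^\beta)$. So the hypotheses persist if $r_1^\beta(1+C/(1-\theta^\beta))\le\eta$. As in Lemma \ref{campanato}, the polynomials converge to an element of $\Po_0$ that gives the desired expansion. We replace it by the element of $\Po$ with the same Taylor polynomial at $z$, at the cost of an error $O(d(z,\cdot)^3)$.
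\end{proof}

\begin{Theorem}\label{bdry}
Assume \eqref{F1}--\eqref{F3}, and let $0<\beta\le\alpha$ with $\beta<\alpha_0$. Suppose $\partial\Omega$ is smooth and non-characteristic near $z_*$. Let $u$ be a viscosity solution of \eqref{eq} which, near $z_*$, is continuous up to $\partial\Omega$ and agrees on $\partial\Omega$ with a smooth function $g$. Then $z_*\notin\overline\Sigma$. Moreover, $\nabla_Xu$ and $X^2u$ extend to functions that are $\beta$-H\"older continuous for $d$ in a neighborhood of $z_*$ in $\overline\Omega$.
\end{Theorem}

\begin{proof}
The function $u-g$ solves an equation of the same type with a larger $K$, so we may assume $g=0$. Let $y\in\Omega$ be close to $z_*$, and let $r=d(y,\partial\Omega)=d(y,z)$ with $z\in\partial\Omega$. By Lemma \ref{bexp}, $|u-P_z|\le8Lr^{2+\beta}$ in $B_r(y)$. Thus $\E(y,r)\le Cr^\beta<\eta_*$ when $r$ is small, and $y\notin\Sigma$ by the proof of Theorem \ref{partial}.

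For small $r$, Corollary \ref{flat} applies in $B_r(y)$ with $P=P_z$ and $\e=\max\{8L,(2+L)/\eta\}\,r^\beta$. It gives $P_y\in\Po$, of bounded norm, with
\begin{equation}\label{final}
|u-P_y|\le C\,d(y,\cdot)^{2+\beta}
\end{equation}
in $B_r(y)$, where $C$ does not depend on $y$. In particular $|P_y-P_z|\le Cr^{2+\beta}$ in $B_r(y)$. By \eqref{inverse}, $|P_y-P_z|\le Cr^\beta t^2$ in $B_t(y)$ for $t\ge r$. So \eqref{final} holds in all of $\Omega\cap B_{r_1/2}(y)$.

We now have uniform expansions at all points of $\overline\Omega$ near $z_*$. Given two such points $y,y'$ with $t=d(y,y')$, apply \eqref{inverse} to $P_y-P_{y'}$ on a ball of radius $ct$ inside $\Omega\cap B_t(y)$. We get $\|P_y-P_{y'}\|\le Ct^\beta$. Since $\nabla_Xu(y)=\nabla_XP_y(y)$ and $X^2u(y)=X^2P_y(y)$ in $\Omega$, the theorem follows.
\end{proof}

We close by showing that both exceptional sets occur in Heisenberg groups $\mathbb H^k$, written in the usual coordinates $(x,t)\in\R^{2k}\times\R$.

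\begin{Example}\label{example}
{\rm(a)} Nadirashvili and Vl\u adu\c t \cite{NV} found a smooth uniformly elliptic $F$ and a solution $w\in C^{1,1}$ of $F(D^2w)=0$ in a ball of $\R^{12}$ which is not $C^2$ at the origin. Since $D^2w$ is bounded, we may glue $F$ to a fine mollification of itself outside a compact set, and so arrange \eqref{F3}. The function $u(x,t)=w(x)$ solves $F(D_X^2u)=0$ in $\mathbb H^6$, and it is singular along the $t$-axis.

{\rm(b)} The origin is characteristic for $\{t>0\}\subset\mathbb H^k$. Let $\sum X_i^2u=0$ in this half-space near the origin, with $u=|x|^2$ on $\{t=0\}$. A second order expansion of $u$ at the origin would have the form $|x|^2+at$. By the touching argument of Lemma \ref{residual}, its sub-Laplacian would vanish, whereas it equals $4k$. This obstruction goes back to Jerison \cite{Jerison}. Conditions on the data under which an expansion does hold at this point are given in \cite{AT}.
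\end{Example}

\end{document}
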